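# Pseudoeffective semistable bundles, almost flat subsheaves and holonomy invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakayama classified the semistable bundles of rank two whose normalized tautological class is pseudoeffective. We solve the corresponding problem in every rank: a semistable $\mathbb Q$-twisted bundle of slope zero is pseudoeffective if and only if its symmetric powers contain almost flat subsheaves. This condition is read off from the invariant theory of the holonomy group. For polystable bundles the subsheaves can be taken flat, but for semistable bundles they cannot in general. As applications, we prove the Fu–Liu conjecture for Fano manifolds with stable tangent bundle and characterize the non-uniruled manifolds with pseudoeffective tangent bundle.

## 1. Introduction

### 1.1. Positivity of semistable bundles

Let $X$ be a complex projective manifold of dimension $n\ge2$. Degrees and slope stability are taken with respect to a fixed very ample divisor $H$. For a vector bundle $E$ of rank $r$, let $\pi:\mathbb P(E)\to X$ be the bundle of rank one quotients, with tautological class $\Lambda$. The $\mathbb Q$-twisted bundle $E\langle\delta\rangle$ is *pseudoeffective* if $\Lambda+\pi^*\delta$ is. The *normalization* of $E$ is its twist by $-c_1(E)/r$.

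Nakayama asked which twists of $E$ are pseudoeffective [Nak, IV.4]. If $E$ is semistable, they all satisfy $(c_1(E)+r\delta)\cdot H^{n-1}\ge0$. We are concerned with the extremal case.

**1.1. Problem.** *Let $E$ be semistable and let $\delta\in N^1(X)_{\mathbb Q}$ satisfy*
$$(c_1(E)+r\delta)\cdot H^{n-1}=0.\tag{1.1}$$
*When is $E\langle\delta\rangle$ pseudoeffective? In particular, which semistable bundles have pseudoeffective normalization?*

**1.2. Theorem** [Nak, IV, Theorem 4.8]. *Let $E$ be semistable of rank two, with normalization pseudoeffective but not nef. Then one of the following holds.*

1. *$E$ is a sum of two line bundles of the same degree.*
2. *$E$ is the direct image of a line bundle under an étale double cover.*
3. *$E$ is an extension of $\mathcal I_Z\otimes L'$ by $L$, where $L\equiv L'$ and $Z$ has codimension two.*

Druel treated stable sheaves of rank at most three [Dr]. Höring and Peternell proved that a pseudoeffective bundle of degree zero has $c_1^2\cdot H^{n-2}=c_2\cdot H^{n-2}=0$ when its symmetric powers are stable [HP1, Theorem 1.1]. This was the last step in the singular Beauville–Bogomolov decomposition; see [CCP] for an approach through direct images. To our knowledge, Problem 1.1 has remained open beyond such cases, even for stable bundles.

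For a stable reflexive sheaf $\mathcal V$ of degree zero, put
$$\Delta(\mathcal V)=(2c_2(\mathcal V)-c_1(\mathcal V)^2)\cdot H^{n-2}.$$
Bogomolov's inequality and the Hodge index theorem give $\Delta(\mathcal V)\ge0$. Equality holds exactly when $\mathcal V$ is *Hermitian flat*, that is, defined by a unitary representation of $\pi_1(X)$ [BS].

Choose an integer $e\ge1$ and a line bundle $M\equiv e\delta$, and set
$$E_m=S^{em}E\otimes M^{\otimes m}.$$
These bundles are semistable of degree zero. Our main result answers Problem 1.1.

**1.3. Theorem.** *Let $E$ be semistable and assume (1.1). The following are equivalent.*

1. *$E\langle\delta\rangle$ is pseudoeffective.*
2. *There is a constant $C$ such that every $E_m$ contains a stable reflexive subsheaf $\mathcal V$ of degree zero with $\Delta(\mathcal V)\le C\operatorname{rk}\mathcal V$.*
3. *The infimum of $\Delta(\mathcal V)/(m^2\operatorname{rk}\mathcal V)$, over all $m\ge1$ and all stable reflexive subsheaves $\mathcal V\subset E_m$ of degree zero, is $0$.*
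4. *The moment set $\mathcal P$ defined below contains $0$.*

### 1.2. Holonomy and non-vanishing

For a general point $x$, the ring $R=\bigoplus_m E_{m,x}$ carries an action of a linear algebraic group $G$, the *holonomy group*. For stable bundles this group was introduced by Balaji and Kollár [BK]. Let $U$ be its unipotent radical.

The group $G/U$ has a connected normal subgroup $N$, its *curved part*, with the following property: a representation of $G/U$ defines a Hermitian flat bundle if and only if $N$ acts trivially on it. The *moment set* $\mathcal P$ is the closure of the set of all $\lambda/m$, where $m\ge 1$ and $\lambda$ is a highest weight of $N$ in $R_m^U$.

**1.4. Corollary.** *In Theorem 1.3, suppose that $R^U$ is finitely generated. This holds if $E$ is polystable or if $r\le3$. Then $E\langle\delta\rangle$ is pseudoeffective if and only if some $E_m$, $m\ge1$, contains a non-zero Hermitian flat bundle.*

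Thus, for a polystable bundle on a simply connected manifold, a pseudoeffective normalized tautological class has an effective multiple. The hypothesis of finite generation cannot be removed.

**1.5. Proposition.** *There is a semistable bundle of rank $34$ with trivial determinant on a rational surface which is pseudoeffective, although none of its positive symmetric powers has a non-zero section.*

### 1.3. Tangent bundles

Fu and Liu conjectured a list of the Fano manifolds of Picard number one with pseudoeffective normalized tangent bundle [FL, Conjecture 1.2]. We confirm it when the tangent bundle is stable.

**1.6. Theorem.** *Let $X$ be rationally connected of dimension at least $3$, with $T_X$ stable for some polarization. Then the normalization of $T_X$ is pseudoeffective if and only if $X$ is a quadric, $\mathrm{Gr}(k,2k)$, $\mathbb S_{2k}$, $\mathrm{LG}(k,2k)$ or $E_7/P_7$.*

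This covers the Fano manifolds of Picard number one which are Kähler–Einstein or have dimension at most five [PW, Hw]. The conjecture remains open when $T_X$ is not stable.

If $X$ is not uniruled and $T_X$ is pseudoeffective, then $T_X$ has a non-zero summand with $c_1=0$ by [HP2]. We obtain a necessary and sufficient condition.

**1.7. Theorem.** *Let $X$ be a non-uniruled projective manifold. Then $T_X$ is pseudoeffective if and only if it has a non-zero Hermitian flat direct summand.*

Jia, Lee and Zhong asked whether such a manifold must have a finite étale cover with positive irregularity [JLZ]. Example 5.1 shows that it need not.

The proof of Theorem 1.3 starts from a divisor whose class is very close to $me(\Lambda+\pi^*\delta)$. Restricting to curves shows that its multiplier ideal is invariant under holonomy. Riemann–Roch then bounds the weights occurring in this ideal, independently of $m$.

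Section 2 sets up the holonomy group, and Section 3 proves Theorem 1.3 and Corollary 1.4. Tangent bundles are treated in Section 4 and the examples in Section 5.

## 2. Sheaves of degree zero and their holonomy

### 2.1. The holonomy group

Semistable reflexive sheaves of degree zero form a rigid abelian tensor category, in which cokernels and tensor products are replaced by their reflexive hulls. Its simple objects are the stable sheaves. Tensor products of polystable objects are polystable [BS, BK].

Let $\mathcal T$ be the subcategory of subquotients of direct sums of the bundles $E_1^{\otimes a}\otimes(E_1^*)^{\otimes b}$. It contains every $E_m$. Fix a Jordan–Hölder filtration of $E_1$, and let $X^\circ$ be the open set where it is a filtration by subbundles.

**2.1. Lemma.** *Over $X^\circ$, all objects of $\mathcal T$ are locally free and all subobjects are subbundles.*

*Proof.* Call an object *good* if it has a Jordan–Hölder filtration $(\mathcal V_i)$ which, over $X^\circ$, is a filtration of a bundle by subbundles. Tensor products of the factors of $E_1$ and their duals are polystable and locally free over $X^\circ$. Hence sums of the bundles $E_1^{\otimes a}\otimes(E_1^*)^{\otimes b}$ are good.

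Let $\mathcal S$ be a simple subobject of a good object $\mathcal V$, and take $i$ minimal with $\mathcal S\subset\mathcal V_i$. Then $\mathcal S\to(\mathcal V_i/\mathcal V_{i-1})^{**}$ is an isomorphism. So $\mathcal S$ is a subbundle over $X^\circ$, and the quotient is good. Induction on the length proves the lemma. ∎

The fibre at $x\in X^\circ$ is therefore a fibre functor. It identifies $\mathcal T$ with the category of representations of a group $G\subset\mathrm{GL}(E_{1,x})$ [DM]. The multiplication maps $E_m\otimes E_{m'}\to E_{m+m'}$ lie in $\mathcal T$, so $G$ acts on the graded domain $R$, which has dimension $r$.

Put $L=G/U$. Its representations correspond to the polystable objects. In particular, *the stable reflexive subsheaves of $E_m$ of degree zero correspond to the irreducible $L$-submodules of $R_m^U$.*

Let $X^1$ be the open set where the reflexive hulls of the factors of $E_1$ are locally free. Its complement has codimension at least three. All polystable objects are locally free on $X^1$, so they are associated with a principal $L$-bundle $P\to X^1$. The finite étale cover $X'=P/L^\circ\to X^1$ is connected, since $H^0(\mathcal O_{X'})=\mathbb C[L/L^\circ]^L=\mathbb C$.

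If $E$ is polystable, then $U=1$ and $X^1=X$.

### 2.2. The curved part

Let $T$ be a maximal torus of $G$, identified with its image in $L$. Let $\Xi$ be its rational character space, and let $\mathsf W$ be the Weyl group of $L^\circ$. Sums over the weights of a module always count multiplicities.

**2.2. Lemma.** *There is a positive semidefinite rational quadratic form $q$ on $\Xi$, invariant under the normalizer of $T$ in $L$, such that*
$$\Delta(\mathcal V)=\sum_{\chi\text{ weight of }V}q(\chi)\tag{2.1}$$
*for every irreducible $L$-module $V$ with associated sheaf $\mathcal V$.*

*Proof.* A general intersection $S$ of $n-2$ members of $|H|$ lies in $X^1$. Let $S'\subset X'$ be its preimage. The $L^\circ$-bundle $P\to X'$ defines a linear form
$$\ell:(S^2\Xi)^{\mathsf W}=H^4(BL^\circ,\mathbb Q)\to\mathbb Q,\qquad \ell(u)=-\frac1{[L:L^\circ]}\int_{S'}u(P).$$
Define $q(\chi)$ as the value of $\ell$ on the $\mathsf W$-average of $\chi^2$. Since $2\,\mathrm{ch}_2(V)=\sum\chi^2$, we obtain (2.1). Conjugation by an element of $L$ corresponds to a deck transformation of $S'$, which gives the invariance.

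By $\mathsf W$-invariance, $q$ is the orthogonal sum of a form on the characters of $L^\circ$ and of multiples of the Killing forms of the simple factors. Apply (2.1) and $\Delta\ge0$ to the $L$-modules induced from the characters of $L^\circ$ and from the adjoint representations of the simple factors. This shows that every summand is semidefinite. ∎

Consider the characters of $L^\circ$ with $q=0$, together with the adjoint representations of the simple factors on which $q$ vanishes. We define $N$ to be the identity component of their common kernel. It is normal in $L$.

The kernel of $q$ consists of the weights that are trivial on the maximal torus $T_N=(T\cap N)^\circ$. Hence
$$q(\chi)=\|\chi|_{T_N}\|^2$$
for a Euclidean norm on the weights of $N$. By (2.1), a polystable object is Hermitian flat if and only if $N$ acts trivially on it.

**2.3. Lemma.** *There is $c\ge1$ with the following property. Let $V$ be an irreducible $L$-module with associated sheaf $\mathcal V$, and let $\lambda$ be a highest weight of $N$ in $V$. Then:*

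1. *$c^{-1}\|\lambda\|^2\le\Delta(\mathcal V)/\operatorname{rk}\mathcal V\le\|\lambda\|^2$;*
2. *$H^0(X,\mathcal V(aH))\ne0$ for some integer $0\le a\le c(\|\lambda\|+1)$.*

*Proof.* (1) The irreducible $N$-submodules of $V$ are conjugate under $L$. So $\Delta(\mathcal V)/\operatorname{rk}\mathcal V$ is the mean of $\|\chi\|^2$ over the weights of the $N$-module of highest weight $\lambda$. The upper bound follows by convexity.

For the lower bound, note that the central component of $\chi$ is constant. For a simple factor $\mathfrak s$, the trace of the Casimir operator shows that the mean of $(\chi_{\mathfrak s},\chi_{\mathfrak s})$ is
$$\frac{\operatorname{rk}\mathfrak s}{\dim\mathfrak s}(\lambda_{\mathfrak s},\lambda_{\mathfrak s}+2\rho_{\mathfrak s})\ \ge\ \frac{\operatorname{rk}\mathfrak s}{\dim\mathfrak s}(\lambda_{\mathfrak s},\lambda_{\mathfrak s}).$$

(2) Subdivide the dominant cone of $N$ into finitely many pointed rational cones, and choose generators of their monoids of weights. Every dominant $\lambda$ is then a sum of $k\le c'\|\lambda\|$ generators, with $c'$ fixed. Let $V_0$ be an $L$-module in which all these generators occur as highest weights of $N$.

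The $L$-module $\operatorname{Hom}_N(V_0^{\otimes k},V)$ is non-zero, and $N$ acts trivially on it. It defines a Hermitian flat bundle $\mathcal F$, together with a non-zero map
$$\mathcal F\otimes\mathcal V_0^{\otimes k}\to\mathcal V.$$
By Kodaira–Nakano vanishing and Castelnuovo–Mumford regularity, $\mathcal F(a_0H)$ is globally generated for some $a_0$ depending only on $(X,H)$. If $\mathcal V_0(a_1H)$ is globally generated, we may take $a=a_0+ka_1$. ∎

## 3. Multiplier ideals and proof of Theorem 1.3

Write $\mathbb P=\mathbb P(E)$ and $\xi=e\Lambda+\pi^*M$, so that $\pi_*\mathcal O(m\xi)=E_m$. Fix an integer $b\ge0$ such that $-K_{\mathbb P}+b\pi^*H$ is ample, and put $A=(b+n+1)H$.

### 3.1. A subsheaf of degree zero

Direct images twisted by multiplier ideals were used for this kind of question in [CCP]. We need only Nadel vanishing and the generic restriction theorem [La, §§9.4–9.5].

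**3.1. Proposition.** *If $\xi$ is pseudoeffective, then every $E_m$ has a non-zero subsheaf $\mathcal W$ of degree zero such that $\mathcal W(A)$ is globally generated.*

*Proof.* Choose a rational number $\varepsilon>0$ with $\varepsilon\operatorname{rk}(E_m)H^n<1$. Since $\xi$ is pseudoeffective and $\pi$-ample, $m\xi+\varepsilon\pi^*H$ is big. Take an effective $\mathbb Q$-divisor $D$ in this class and set
$$\mathcal W=\pi_*\big(\mathcal J(D)\otimes\mathcal O(m\xi)\big)\subset E_m.$$

*Step 1: global generation.* The class
$$m\xi+k\pi^*H-K_{\mathbb P}-D\equiv-K_{\mathbb P}+(k-\varepsilon)\pi^*H$$
is ample for $k\ge b+1$. By Nadel vanishing, $\mathcal J(D)\otimes\mathcal O(m\xi)$ has no higher direct images, and $H^i(\mathcal W(kH))=0$ for $i>0$ and $k\ge b+1$. Thus $\mathcal W(A)$ is $0$-regular, hence globally generated.

*Step 2: $\mathcal W\ne0$.* On a general fibre $\mathbb P^{r-1}$, the divisor $D_x$ has degree $em$. Nadel vanishing gives $H^i(\mathcal J(D_x)(em-i))=0$ for $1\le i\le r-1$. So $\mathcal J(D_x)(em)$ is globally generated. Generic restriction and base change give $\mathcal W\neq0$.

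*Step 3: the degree.* Let $C$ be a general complete intersection curve of members of $|kH|$, with $k\gg0$. Then $E|_C$ is semistable by the Mehta–Ramanathan theorem, so $-K_{\mathbb P_C/C}$ is nef. Applying generic restriction and the vanishing of $R^1\pi_*$ to one hypersurface at a time, we get
$$\mathcal W|_C=\pi_*\big(\mathcal J(D_C)\otimes\mathcal O(m\xi)\big).$$

Suppose that $\mathcal W|_C$ has a semistable quotient bundle $Q$ with $\mu(Q)<-\varepsilon H\cdot C$. Let $\eta$ be the tautological class of $\mathbb P(Q^*)$. Then $\eta-\varepsilon H$ is ample and $-K_{\mathbb P(Q^*)/C}$ is nef.

On $Y=\mathbb P_C\times_C\mathbb P(Q^*)$, omitting pull-backs, the class
$$m\xi+\eta+K_C-K_Y-D_C\equiv(\eta-\varepsilon H)-K_{\mathbb P(Q^*)/C}-K_{\mathbb P_C/C}$$
is therefore ample. Multiplier ideals commute with smooth pull-back. Nadel vanishing and the Leray spectral sequence now give
$$H^1(C,\mathcal W|_C\otimes Q^*\otimes K_C)=0.$$
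But this group surjects onto $H^1(C,K_C)\neq0$, a contradiction.

Hence $\mu(\mathcal W|_C)\ge-\varepsilon H\cdot C$, and so
$$\deg\mathcal W\ge-\varepsilon\operatorname{rk}(E_m)H^n>-1.$$
The degree is an integer, and it is non-positive because $E_m$ is semistable. It is therefore zero. ∎

### 3.2. Bounding the weights

The reflexive hull of such a sheaf $\mathcal W$ is a subobject of $E_m$. It corresponds to a $G$-submodule $W\subset R_m$. Put $\alpha=(A^2\cdot H^{n-2})^{1/2}$.

**3.2. Proposition.** *Every weight $\chi$ of $W$ satisfies $q(\chi)^{1/2}\le\alpha\,(1+2^{(r+1)/2})$.*

*Proof.* Let $\mathcal W_j\subset E_{jm}$ be the image of $S^j\mathcal W$. Its reflexive hull corresponds to the span $W_j\subset R_{jm}$ of the products of $j$ elements of $W$. In particular $\deg\mathcal W_j=0$. Put
$$w_j=\dim W_j,\qquad \Sigma_j=\sum_{\psi\text{ weight of }W_j}q(\psi).$$
For large $j$, the number $w_j$ is a polynomial in $j$ of some degree $d\le r-1$.

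The sheaf $\mathcal W_j$ has a filtration whose quotients are torsion-free with stable reflexive hulls of degree zero. Passing to a reflexive hull adds an effective cycle to $\mathrm{ch}_2$. By (2.1),
$$2\,\mathrm{ch}_2(\mathcal W_j(jA))\cdot H^{n-2}\le j^2\alpha^2w_j-\Sigma_j.\tag{3.1}$$

We now bound the left side from below. Consider
$$p:Z=\operatorname{Proj}_X\bigoplus_j\mathcal W_j(jA)\to X.$$
The variety $Z$ has dimension $n+d$, and $\mathcal O_Z(1)$ is globally generated. For $j\gg0$ we have $Rp_*\mathcal O_Z(j)=\mathcal W_j(jA)$. Put $\sigma=(1-[\mathcal O(-H)])^{n-2}\in K_0(X)$. Asymptotic Riemann–Roch on $Z$ gives
$$\chi\big([\mathcal W_j(jA)]\cdot\sigma\big)=\frac{\mathcal O_Z(1)^{d+2}\cdot p^*H^{n-2}}{(d+2)!}\,j^{d+2}+O(j^{d+1}),$$
and the displayed coefficient is non-negative.

The class $c_1(\mathcal W_j(jA))$ is effective of degree $O(jw_j)$, so its norm in $N^1(X)$ is $O(jw_j)$. By Hirzebruch–Riemann–Roch on $X$, the same Euler characteristic therefore equals
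$$\mathrm{ch}_2(\mathcal W_j(jA))\cdot H^{n-2}+O(j^{d+1}).$$
Together with (3.1), this yields
$$\limsup_{j\to\infty}\frac{\Sigma_j}{j^2w_j}\le\alpha^2.\tag{3.2}$$

Finally, let $f\in W$ be a non-zero vector of weight $\chi$. Since $R$ is a domain, multiplication by $f^j$ embeds $W_j$ in $W_{2j}$, shifting every weight by $j\chi$. Minkowski's inequality gives
$$j\,q(\chi)^{1/2}\,w_j^{1/2}\le\Sigma_j^{1/2}+\Sigma_{2j}^{1/2}.$$
Divide by $jw_j^{1/2}$, and use (3.2) and $w_{2j}/w_j\to2^d$. We obtain $q(\chi)^{1/2}\le\alpha(1+2\cdot2^{d/2})$. ∎

### 3.3. Proof of Theorem 1.3 and Corollary 1.4

*Proof of Theorem 1.3.* Assume (1). Take $W\subset R_m$ as above, and choose an irreducible $G$-submodule of $W$. By Proposition 3.2 and (2.1), the corresponding sheaf satisfies (2) with
$$C=\alpha^2(1+2^{(r+1)/2})^2.$$

Clearly (2) implies (3). Conditions (3) and (4) are equivalent by Lemma 2.3(1).

Assume (4). There are highest weights $\lambda_i$ of $N$ in $R_{m_i}^U$ with $\lambda_i/m_i\to0$. Replacing the highest weight vectors by powers, we may suppose that $m_i\to\infty$. Lemma 2.3(2) gives $H^0(E_{m_i}(a_iH))\neq0$ with $a_i/m_i\to0$. Hence $\xi$ is a limit of effective classes, which is (1). ∎

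*Proof of Corollary 1.4.* The bundle $E_m$ contains a non-zero Hermitian flat bundle if and only if $(R_m^U)^N\ne0$. In that case $0\in\mathcal P$.

Conversely, suppose that $R^U$ is finitely generated. Then so is its ring of invariants under a maximal unipotent subgroup of $N$, by the Hadžiev–Grosshans theorem. The pairs $(m,\lambda)$ occurring in $R^U$ thus form a finitely generated monoid. If $0\in\mathcal P$, the rational cone of this monoid contains $(1,0)$. So the monoid contains some $(m,0)$ with $m\ge1$.

If $E$ is polystable, then $U=1$. If $r\le3$ and $U\ne1$, the field $\operatorname{Frac}(R)^U$ has transcendence degree at most two. As $R$ is normal, $R^U$ is then finitely generated by Zariski's finiteness theorem [Za]. ∎

**3.3. Remark.** For the normalization of a rank two bundle we have $G\subset\mathrm{PGL}_2$. Then $0\in\mathcal P$ exactly when $N=1$, or when $N$ is a torus and $U=1$. The first case gives the nef bundles and case (3) of Theorem 1.2. The second gives cases (1) and (2).

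## 4. Tangent bundles

### 4.1. Rationally connected manifolds

We use the main theorem of Hwang and Mok [HM]. Let $X$ be a uniruled projective manifold whose frame bundle reduces holomorphically to a proper connected reductive irreducible subgroup of $\mathrm{GL}_n$. Then $X$ is an irreducible Hermitian symmetric space of compact type.

*Proof of Theorem 1.6.* Assume that the normalization of $T_X$ is pseudoeffective. Since $X$ is simply connected, Corollary 1.4 provides a non-zero section $s$ of $S^{nm}T_X\otimes K_X^{\otimes m}$ for some $m\ge1$.

Endow $T_X$ with a Hermite–Einstein metric [UY]. Its holonomy group $K$ is connected, and it acts irreducibly because $T_X$ is stable. The section $s$ is parallel, by Kobayashi's vanishing theorem.

Let $\widehat G$ be the Zariski closure of $\mathbb C^*\cdot K$. It is connected, reductive and irreducible. It preserves the line spanned by $s(x)$, so $\widehat G\ne\mathrm{GL}_n$. The corresponding reduction of the frame bundle is parallel for the Chern connection, hence holomorphic.

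So $X$ is an irreducible Hermitian symmetric space. Among these spaces, the normalized tangent bundle is pseudoeffective precisely for those listed, by [Sh] and [FL, Theorem 1.14]. ∎

### 4.2. Non-uniruled manifolds

Let $X$ be non-uniruled, so that $K_X$ is pseudoeffective [BDPP]. We need four known facts.

- **(a)** For every subsheaf $F\subset T_X$, the class $-c_1(F)$ is pseudoeffective [CP].
- **(b)** A saturated subsheaf of $T_X$ with $c_1\equiv0$ is a direct summand [LPT, §5].
- **(c)** The Atiyah class of $T_X$ lies in $H^1(S^2\Omega_X\otimes T_X)$ [Ka].
- **(d)** Let $\mathfrak g\subset\mathfrak{gl}(V)$ be semisimple and irreducible. If its prolongation $\mathfrak g^{(1)}=(V^*\otimes\mathfrak g)\cap(S^2V^*\otimes V)$ is non-zero, then $\mathfrak g$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$. This is part of the classification of Cartan and Kobayashi–Nagano [KN].

*Proof of Theorem 1.7.* A Hermitian flat summand is nef, so it makes $T_X$ pseudoeffective. Conversely, assume that $T_X$ is pseudoeffective. By (a) and (b), we can write $T_X=F\oplus Q$, where $F$ is polystable with $c_1(F)\equiv0$, and $Q$ is zero or has $\mu_{\max}(Q)<0$.

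*Step 1: $F$ is non-zero and pseudoeffective.* There are non-zero sections of $S^mT_X(aH)$ with $m\to\infty$ and $a=o(m)$. Each has a non-zero component in some $S^{m-j}F\otimes S^jQ(aH)$. Comparing slopes gives $j=O(a)$. Embed $Q$ in a sum of copies of $\mathcal O(b'H)$. We obtain non-zero sections of $S^{m-j}F((a+b'j)H)$, which proves the claim.

Apply Section 2 to $F$, with $e=1$ and $M=\mathcal O_X$. By Corollary 1.4, $N$ has a non-constant invariant polynomial on $F_x^*$. It suffices to prove that $F_x^N\ne0$. Suppose the contrary.

*Step 2: the Atiyah class.* We work on the étale cover $X'$, which is again non-uniruled. For an $L^\circ$-module $V$, write $\underline V$ for the associated bundle on $X'$. Decompose $F_x=\bigoplus V_i$ into irreducible $L^\circ$-modules, and put $F_i=\underline{V_i}$.

By (a), each $c_1(F_i)$ is numerically trivial. The characters $\det V_i$ span the rational characters of $L^\circ$. Hence $N$ is semisimple, and the Atiyah class of $P\to X'$ has no central component.

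For a simple factor $\mathfrak s$ of $\operatorname{Lie}L$, let $a_{\mathfrak s}\in H^1(\Omega_{X'}\otimes\underline{\mathfrak s})$ be the corresponding component. If $\mathfrak s\subset\operatorname{Lie}N$, then $a_{\mathfrak s}\neq0$, because $\mathrm{ch}_2(\underline{\mathfrak s})\ne0$.

Let $\mathfrak g_i$ be the image in $\mathfrak{gl}(V_i)$ of the derived algebra of $\operatorname{Lie}L$. The Atiyah class $a(F_i)$ lies in $H^1(\Omega_{X'}\otimes\underline{\mathfrak g_i})$. It is non-zero, since $N$ acts non-trivially on $V_i$. As $F_i$ is a summand of $T_{X'}$, fact (c) shows that it also lies in $H^1(S^2F_i^*\otimes F_i)$.

The functor $V\mapsto H^1(\underline V)$ is exact, because $L^\circ$ is reductive. It therefore preserves intersections, and
$$0\ne a(F_i)\in H^1\big(\underline{\mathfrak g_i^{(1)}}\big).$$

*Step 3: conclusion.* By (d), $\mathfrak g_i$ is $\mathfrak{sl}(V_i)$ or $\mathfrak{sp}(V_i)$. It is thus the image of a single simple factor $\mathfrak s_i\subset\operatorname{Lie}N$, and
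$$0\neq a_{\mathfrak s_i}\in H^1(F_i^*\otimes\underline{\mathfrak s_i}).$$
The $F_i^*$ are independent summands of $\Omega_{X'}$, so the factors $\mathfrak s_i$ are pairwise distinct. Hence $N$ acts on $\bigoplus V_i^*$ through the product of the corresponding special linear and symplectic groups. This action has a dense orbit, which contradicts Step 1. ∎

## 5. Two examples

The first example rests on Nagata's counterexample to Hilbert's fourteenth problem.

*Proof of Proposition 1.5.* Let $p_1,\dots,p_{16}\in\mathbb C^3$ represent very general points of $\mathbb P^2$. Let $Y$ be the blow-up at these points, with line class $\ell$ and exceptional classes $e_i$. The group
$$U_0=\Big\{u\in\mathbb C^{16}:\sum u_ip_i=0\Big\}$$
acts on $\mathbb C[x_1,y_1,\dots,x_{16},y_{16}]$ by fixing the $x_i$ and sending $y_i$ to $y_i+u_ix_i$.

Its ring of invariants is the Cox ring of $Y$ [Nag, Mu]. Under this identification, sections of $D=d\ell-\sum m_ie_i$ have degree $d-m_i$ in the pair $(x_i,y_i)$ and total degree $d$ in the $y_i$. Nagata also proved that no positive multiple of $4\ell-\sum e_i$ is effective.

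Let $X$ be a rational surface of Picard number at least $17$. Choose linearly independent divisors $B_1,\dots,B_{16}$ of degree zero, and put $B=\sum B_i$. Since $B^2<0$, Riemann–Roch allows us to assume $h^1(\mathcal O(3B))\ge13$, after multiplying the $B_i$ by a large integer.

Fix an injection $\iota:U_0^*\to H^1(\mathcal O(3B))$. Let $E=\bigoplus E^{(i)}$, where
$$0\to\mathcal O(4B_i)\to E^{(i)}\to\mathcal O(4B_i-3B)\to0$$
is the extension with class $\iota(u_i)$. Then $E$ is semistable of degree zero. It is associated with a principal bundle under $\Gamma=U_0\rtimes\mathbb G_m^{17}$, acting faithfully on the span of the $x_i$ and $y_i$. Consequently $G\subset\Gamma$.

We claim that $U_0\subset G$. Otherwise, some non-zero $\varphi\in U_0^*$ vanishes on $G\cap U_0$. The group $G$ then acts through a diagonalizable group on the two-dimensional $\Gamma$-module defined by $\varphi$. So the extension $\iota(\varphi)$ splits, a contradiction.

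Thus $U=U_0$, and the maximal polystable subsheaf of degree zero of $S^kE$ is
$$\bigoplus_{\sum(d-m_i)=k}H^0\Big(Y,\,d\ell-\sum m_ie_i\Big)\otimes\mathcal O_X\Big(\sum(d-4m_i)B_i\Big).$$
For $k>0$ it has no trivial summand, by Nagata's theorem. Hence $H^0(S^kE)=0$.

On the other hand, $(4m+1)\ell-m\sum e_i$ is effective, since
$$\binom{4m+3}2>16\binom{m+1}2.$$
So $\mathcal O(B)\subset S^{16(3m+1)}E$ for all $m$, and $E$ is pseudoeffective.

We have $\det E=\mathcal O(-40B)$. Choose a stable rank two bundle $E'$ with determinant $\mathcal O(40B)$ [HL, §5.1]. Its holonomy group is irreducible, and it is connected because $X$ is simply connected. It therefore contains $\mathrm{SL}_2$, so every $S^jE'$ is stable.

For $j\ge1$, the Jordan–Hölder factors of $S^kE\otimes S^jE'$ are then stable of degree zero and rank at least two. They have no sections. Hence $E\oplus E'$ has all the required properties. ∎

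**5.1. Example.** Pereira and Touzet observed that Hermitian flat subbundles of $T_X$ occur on non-isotrivial families of abelian varieties [PT]. We take such a family over a base of higher rank.

Let $K$ be a quartic CM field. Choose a Hermitian form $h$ on $K^4$ of signature $(2,2)$ at one archimedean place and $(4,0)$ at the other. A neat congruence subgroup $\Gamma\subset\mathrm{SU}(h,\mathcal O_K)$ is a cocompact lattice in $\mathrm{SU}(2,2)$.

Let $X\to B$ be the associated Kuga family of abelian varieties. It is a projective manifold without rational curves, and $\pi_1(X)=\mathcal O_K^4\rtimes\Gamma$. The definite place contributes a Hermitian flat summand of rank four to $T_{X/B}$. Hence $T_X$ is pseudoeffective.

Finite index subgroups of $\Gamma$ have finite abelianization, by Kazhdan's property (T). They have no coinvariants in $K^4$, by Borel density. So every finite index subgroup of $\pi_1(X)$ has finite abelianization, and every finite étale cover of $X$ has irregularity zero.
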